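\documentclass[12pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\newcommand{\bd}{\partial}
\newcommand{\rmv}{\smallsetminus}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Rank and Finite Quotients]{Hyperbolic Manifolds Whose Rank Is Not Detected by Finite Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By gluing blocks made from $\theta$-graph complements in a cycle, with maps of high distance in the curve complex, we obtain a closed hyperbolic 3-manifold with the following property. The fundamental group of its $n$-fold cyclic cover needs at least $4n+1$ generators, while every finite quotient of that group is generated by $3n+8$ elements. Thus the rank of a hyperbolic 3-manifold group can exceed the rank of its profinite completion by any amount, which answers a question of Reid.
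\end{abstract}

\maketitle

\section{Introduction}

The most accessible lower bounds on the rank $d(G)$ of a 3-manifold group $G$ come from maps onto finite groups. Homology over a finite field, with or without twisting, is the familiar example. The best bound that can be obtained in this way is the \emph{profinite rank} $\wh{d}(G)$, the largest rank of a finite quotient of $G$. It is also the least number of topological generators of the profinite completion of $G$. For a closed orientable 3-manifold $M$ of Heegaard genus $g(M)$ one has
\[
\wh{d}(\pi_1M)\leq d(\pi_1M)\leq g(M).
\]
Li \cite{LiRank} proved that the second inequality can be strict when $M$ is hyperbolic. This paper concerns the first.

For other classes of residually finite groups the comparison is better understood. Linnell and Warhurst \cite{LinWar} showed that $d-\wh{d}\leq 1$ for polycyclic groups, and Noskov \cite{Nos} showed that $d-\wh{d}$ is unbounded on metabelian groups. Word-hyperbolic groups with $\wh{d}<d$ arise from Wise's residually finite form of the Rips construction \cite{Wis}, which can produce a subgroup of small rank that maps onto every finite quotient. That mechanism is unavailable for hyperbolic 3-manifolds, because finitely generated subgroups of their fundamental groups are separable, by work of Agol and Wise \cite{Ago}.

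A different mechanism was found by Kov\'acs and Sim \cite{KovSim} for soluble quotients and by Lucchini \cite{Luc} in general. Rank is additive under free products, by Grushko's theorem, but profinite rank is not: two factors may need their generators for reasons that involve different primes. Applied directly to closed orientable 3-manifolds, this can only produce connected sums.

Reid has asked whether $\wh{d}(\pi_1M)=d(\pi_1M)$ for every hyperbolic 3-manifold $M$ of finite volume; see the surveys \cite{ReiStA, ReiICM}. We know of no earlier counterexample. We show that the answer is no, both for closed and for cusped manifolds, and that the difference is unbounded even among the cyclic covers of one manifold.

\begin{theorem}\label{theorem:Main}
There is a closed orientable hyperbolic 3-manifold $M^1$ which has, for each $n\geq 1$, an $n$-fold cyclic cover $M^n$ with
\[
4n+1\leq d(\pi_1M^n)\leq 4n+7
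\qquad\text{and}\qquad
3n+1\leq \wh{d}(\pi_1M^n)\leq 3n+8 .
\]
Moreover, $M^n$ contains a knot whose complement is hyperbolic of finite volume and whose group satisfies the same inequalities.
\end{theorem}

In these examples $d-\wh{d}\geq n-7$, and $\wh{d}/d$ tends to $3/4$. We do not determine whether this ratio can be arbitrarily small.

The plan of the construction comes from Campisi and Rathbun \cite{CamRat}. To find hyperbolic analogues of the toroidal examples of Bachman and Johnson \cite{BacJoh}, they arranged graph complements in a cycle, so that each block contributes a fixed amount to the invariant under study, and they excluded tori by means of distance in the curve complex. We use this plan to carry the free product phenomenon over to hyperbolic manifolds. Our blocks must have very short relations, so we put the distance into the gluing maps rather than into a bridge surface. The lower bound on rank then comes from a map onto a free product.

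The upper bound has to cover all finite quotients, including those that do not factor through this free product. We obtain it by counting homomorphisms one block at a time and applying the following criterion, whose proof uses ideas of Gasch\"utz \cite{Gas} and of Dalla Volta and Lucchini \cite{DalLuc}.

\begin{theorem}\label{theorem:LiftsBoundRank}
Let $G$ be a finitely generated group and $h$ a positive integer. Suppose that for every finite group $Q$ and every minimal normal subgroup $N$ of $Q$, each homomorphism $G\to Q/N$ has at most $|N|^h$ lifts to $Q$. Then $\wh{d}(G)\leq h+1$.
\end{theorem}

Section \ref{section:Definitions} contains the definitions, the results we quote, and the proof of Theorem \ref{theorem:LiftsBoundRank}. Section \ref{section:Main} contains the proof of Theorem \ref{theorem:Main}.

\section{Definitions}
\label{section:Definitions}

All manifolds and surfaces are orientable. A properly embedded annulus is \emph{essential} if it is incompressible and boundary incompressible. In an irreducible manifold with incompressible boundary, every incompressible annulus is either essential or boundary parallel.

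\begin{definition}
Let $F$ be a closed connected surface of genus at least two. The vertices of the \emph{curve complex} $\mathcal{C}(F)$ are the isotopy classes of essential simple closed curves in $F$, and two vertices are adjacent if they have disjoint representatives. We write $d_{\mathcal{C}}$ for the resulting path metric on the vertices.
\end{definition}

A pseudo-Anosov map of $F$ has unbounded orbits in $\mathcal{C}(F)$ \cite{MasMin}. In particular, $\mathcal{C}(F)$ has infinite diameter.

\begin{definition}
Let $F$ be a boundary component of a compact 3-manifold $X$. The \emph{annulus set} $\mathcal{A}(X,F)\subset\mathcal{C}(F)$ consists of the curves in $F$ that occur as a boundary component of an essential annulus in $X$.
\end{definition}

\begin{lemma}[Li, Lemma 3.2 of \cite{LiAmal}]\label{lemma:AnnulusSet}
Let $X$ be a compact, connected, irreducible 3-manifold with incompressible boundary, and let $F$ be a component of $\bd X$. If $X$ is not an $I$-bundle, then $\mathcal{A}(X,F)$ has diameter at most $2$ in $\mathcal{C}(F)$.
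\end{lemma}

We turn to the algebra.

\begin{definition}
The \emph{rank} $d(G)$ of a finitely generated group $G$ is the least size of a generating set. The \emph{profinite rank} $\wh{d}(G)$ is the maximum of $d(Q)$ over all finite quotients $Q$ of $G$.
\end{definition}

Neither number increases when $G$ is replaced by a quotient.

\begin{definition}
Let $N$ be a normal subgroup of a group $Q$. A \emph{lift} of a homomorphism $\bar\rho\colon G\to Q/N$ is a homomorphism $\rho\colon G\to Q$ whose composition with $Q\to Q/N$ is $\bar\rho$. Neither map is required to be onto.
\end{definition}

Recall that a minimal normal subgroup of a finite group is either an elementary abelian $p$-group or a direct product of nonabelian simple groups. For the second case we need two known results, both of which rest on the classification of finite simple groups.

\begin{theorem}[Guralnick--Robinson \cite{GurRob}]\label{theorem:Classes}
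A finite group $N$ with no nontrivial soluble normal subgroup has at most $|N|^{1/2}$ conjugacy classes.
\end{theorem}

\begin{theorem}[Lucchini--Menegazzo \cite{LucMen}, Detomi--Lucchini \cite{DetLuc}]\label{theorem:Half}
Let $L$ be a finite noncyclic group with a unique minimal normal subgroup $N$. Suppose that $k\geq 2$ and that $x_1,\dots,x_k$ generate $L$ modulo $N$. Then $z_1x_1,\dots,z_kx_k$ generate $L$ for at least half of the tuples $(z_1,\dots,z_k)\in N^k$.
\end{theorem}

To be precise, \cite{LucMen} gives $d(L)=\max\{2,d(L/N)\}\leq k$. For $k\geq d(L)$, \cite{DetLuc} shows that at least half of the $k$-tuples which generate $L$ modulo $N$ generate $L$. By Gasch\"utz's lemma \cite{Gas}, the proportion is the same over each generating $k$-tuple of $L/N$.

\begin{proof}[Proof of Theorem \ref{theorem:LiftsBoundRank}]
Put $k=h+1\geq 2$. Suppose that $G$ has a finite quotient $Q$ with $d(Q)>k$, and choose one of least order. Let $N$ be a minimal normal subgroup of $Q$, and let $\bar\rho\colon G\to Q/N$ be the induced surjection. By the choice of $Q$, there are $x_1,\dots,x_k$ which generate $Q$ modulo $N$. For $z=(z_1,\dots,z_k)\in N^k$ let
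\[
H_z=\langle z_1x_1,\dots,z_kx_k\rangle .
\]
Then $H_zN=Q$ and $H_z\neq Q$, so $H_z\cap N\neq N$.

\begin{claim}\label{claim:Complements}
If $N$ is abelian, then $H_z\cap N=1$ for all $z$. If $N$ is nonabelian, then $H_z\cap N=1$ for at least half of the tuples $z$.
\end{claim}

\begin{proof}
By the minimality of $N$, it is enough to show that $H_z\cap N$ is normal in $Q$. Let $C$ be the centralizer of $N$ in $Q$. Both $H_z$ and $C$ normalize $H_z\cap N$, so it is enough to show that $H_zC=Q$. If $N$ is abelian this always holds, because $N\leq C$.

If $N$ is nonabelian, then $N\cap C=1$, and $N$ maps isomorphically onto a minimal normal subgroup of $L=Q/C$. This subgroup has trivial centralizer in $L$: if $[q,N]\leq C$, then $[q,N]\leq N\cap C=1$, so $q\in C$. It is therefore the only minimal normal subgroup of $L$. By Theorem \ref{theorem:Half}, $H_z$ maps onto $L$ for at least half of the tuples $z$.
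\end{proof}

Whenever $H_z\cap N=1$, there is a homomorphic section $s_z\colon Q/N\to Q$ with $s_z(x_iN)=z_ix_i$ for all $i$. The map $s_z\circ\bar\rho$ is a lift of $\bar\rho$. Since $\bar\rho$ is onto, distinct tuples give distinct lifts. By Claim \ref{claim:Complements}, there are at least $|N|^{h+1}$ lifts if $N$ is abelian, and at least $|N|^{h+1}/2$ lifts if it is not. In the latter case $|N|\geq 60$. Either way there are more than $|N|^h$ lifts, contrary to the hypothesis.
\end{proof}

\section{Theorem \ref{theorem:Main}}
\label{section:Main}

Throughout this section we use the two words
\[
u_m(a,b)=a^mb^{-2}
\qquad\text{and}\qquad
w(a,b)=(ab)^2b^{-2}=abab^{-1},
\]
and the dihedral group $D_m=\langle a,b\mid a^m,\ b^2,\ (ab)^2\rangle$ of order $2m$. Both words are trivial in $D_m$. Only $m=2$ and $m=3$ will occur.

\subsection{The construction}

Let $\Sigma$ be a pair of pants with boundary circles $C_1,C_2,C_3$. Choose a point $v$ in its interior and embedded arcs $\tau_i$ from $v$ to $C_i$ which meet only at $v$. Let $x_i\in\pi_1(\Sigma,v)$ run out along $\tau_i$, once around $C_i$, and back. We label and orient the circles so that $x_1x_2x_3=1$, and we set $a=x_1$ and $b=x_2$.

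Let $V=\Sigma\times[0,1]$. This genus two handlebody is the exterior of a planar $\theta$-graph in $S^3$. Projection to $\Sigma$ identifies $\pi_1(V,(v,0))$ with the free group on $a$ and $b$.

Fix $m\in\{2,3\}$ and put $(k_1,k_2,k_3)=(m,2,-2)$. Let $\Theta\subset\bd V$ be the graph with vertices $(v,0)$ and $(v,1)$ and three edges $e_1,e_2,e_3$, as follows. The edge $e_i$ follows $\tau_i\times\{0\}$, climbs the annulus $C_i\times[0,1]$ while winding $k_i$ times around it, and returns along $\tau_i\times\{1\}$. Thus $e_i$ projects to $x_i^{k_i}$. Let $R_-$ be a regular neighborhood of $\Theta$ in $\bd V$, and let $R_+$ be the complement of a slightly larger open regular neighborhood. These are the two sides of a pretzel surface, and the calculation below is the usual one for such surfaces; compare \cite{CroTro}.

\begin{lemma}\label{lemma:Pants}
The surfaces $R_-$ and $R_+$ are pairs of pants, joined in $\bd V$ by three annuli $A_1,A_2,A_3$. Furthermore,
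\begin{enumerate}
\item the image of $\pi_1(R_-,(v,0))$ in $\pi_1V$ is generated by $u_m(a,b)$ and $w(a,b)$,
\item $R_-$ and $R_+$ are $\pi_1$-injective in $V$, and
\item the natural surjection $\pi_1V\to D_m$ is trivial on $\pi_1R_-$ and on $\pi_1R_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dehn twists in the annuli $C_i\times[0,1]$ remove the winding of the edges, so for the first assertion we may suppose that every $k_i$ is zero. Cutting $\Sigma$ along $\tau_1\cup\tau_2\cup\tau_3$ gives a disk which meets $\bd\Sigma$ in three arcs. The surface $R_+$ is the double of that disk along those arcs, which is a pair of pants. Then $R_-$ is connected, has three boundary circles, and has Euler characteristic $-1$, so it is a pair of pants as well.

The loops $e_1e_2^{-1}$ and $e_3e_2^{-1}$ generate $\pi_1R_-$. They project to $a^mb^{-2}$ and $(ab)^2b^{-2}$, which proves (1).

The first homology of a pair of pants is generated by its boundary curves. Hence $H_1(R_-)$ and $H_1(R_+)$ have the same image in $H_1(V)$. By (1), this image is generated by $m[a]-2[b]$ and $2[a]$, so it is not cyclic. The image of $\pi_1R_\pm$ is therefore a noncyclic two-generator subgroup of a free group, and so is free of rank two. Free groups of finite rank are Hopfian, and (2) follows.

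By (1), $\pi_1R_-$ is trivial in $D_m$. The group $\pi_1R_+$ is generated by loops freely homotopic to the boundary curves of $R_-$, so it is trivial in $D_m$ too.
\end{proof}

Let $T_1,T_2,T_3$ be tori, each with one open disk removed. Form the \emph{block} $X_m$ by attaching each $T_i\times[-1,1]$ to $V$, identifying $\bd T_i\times[-1,1]$ with $A_i$ so that $\bd T_i\times\{\pm1\}\subset\bd R_\pm$. The boundary of $X_m$ consists of two closed surfaces of genus three,
\[
F_\pm=R_\pm\cup\bigcup_{i=1}^3 \bigl(T_i\times\{\pm1\}\bigr).
\]
Let $\gamma_\pm$ be the boundary circle of $A_1$ which lies in $F_\pm$.

\begin{lemma}\label{lemma:Block}
The block $X_m$ has the following properties.
\begin{enumerate}
\item The group $\pi_1(X_m,(v,0))$ is generated by $a$, $b$ and $\pi_1F_-$. The elements $u_m(a,b)$ and $w(a,b)$ lie in $\pi_1F_-$.
\item There is a surjection $\pi_1X_m\to D_m$ which is trivial on $\pi_1F_-$ and on $\pi_1F_+$.
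\item The manifold $X_m$ is irreducible, has incompressible boundary, and contains no incompressible torus.
\item Every curve in $\mathcal{A}(X_m,F_\pm)$ is within distance $2$ of $\gamma_\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
By van Kampen's theorem, $\pi_1X_m$ is obtained from $\pi_1V$ by amalgamating the three groups $\pi_1T_i$ along the cyclic groups $\pi_1A_i$. We may join the base point to each $T_i\times\{-1\}$ by a path in $R_-$, so (1) follows from Lemma \ref{lemma:Pants}(1). By Lemma \ref{lemma:Pants}(3), the map $\pi_1V\to D_m$ extends to $\pi_1X_m$ by the trivial map on each $\pi_1T_i$. This proves (2).

The annuli $A_i$ are $\pi_1$-injective on both sides, by Lemma \ref{lemma:Pants}(2), and they cut $X_m$ into handlebodies. Hence they are incompressible and $X_m$ is irreducible.

Suppose that $F_\pm$ has a compressing disk, and choose one meeting the $A_i$ in as few components as possible. A circle of intersection could be removed by an innermost disk argument. An arc of intersection has both ends on the same boundary circle of some $A_i$, so it cuts a disk off $A_i$. Surgery along an outermost such disk would give a compressing disk with fewer intersections. So the disk lies in $V$ or in some $T_i\times[-1,1]$. This is impossible, since $R_\pm$ and $T_i\times\{\pm1\}$ are $\pi_1$-injective there.

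Suppose that $X_m$ contains an incompressible torus, and isotope it to meet the $A_i$ minimally. If it meets $A_i$, then it meets $T_i\times[-1,1]$ in incompressible annuli with boundary in $A_i$. An incompressible surface in $T_i\times[-1,1]$ with boundary in $A_i$ is either horizontal or an annulus parallel into $A_i$. Since $T_i$ is not an annulus, our annuli are parallel into $A_i$, contradicting minimality. So the torus lies in a handlebody, which is again impossible. This proves (3).

By (2), $\pi_1F_-$ is a proper subgroup of $\pi_1X_m$, so $X_m$ is not a product. As it has two boundary components, it is not an $I$-bundle. The annulus $A_1$ is incompressible and joins different components of $\bd X_m$, so it is essential. Thus $\gamma_\pm\in\mathcal{A}(X_m,F_\pm)$, and (4) follows from Lemma \ref{lemma:AnnulusSet}.
\end{proof}

Orient $X_2$ and $X_3$. Choose orientation-reversing homeomorphisms from the surface $F_+$ of each block to the surface $F_-$ of the other. After composing with powers of pseudo-Anosov maps, we may assume that each of these two gluing maps $\phi$ satisfies
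\begin{equation}\label{equation:Distance}
d_{\mathcal{C}}(\phi(\gamma_+),\gamma_-)\geq 5 .
\end{equation}

Given $n\geq1$, let $Y_1,\dots,Y_{2n}$ be blocks, where $Y_j$ is a copy of $X_{m_j}$, with $m_j=2$ for odd $j$ and $m_j=3$ for even $j$. Using the chosen maps, glue the surface $F_+$ of $Y_j$ to the surface $F_-$ of $Y_{j+1}$, with indices modulo $2n$. Call the resulting closed manifold $M^n$, and call the $j$th gluing surface $F_j$. Then $M^n$ is the $n$-fold cyclic cover of $M^1$ dual to $F_0$.

Each $F_j$ carries a curve $\gamma_+$ from one side and a curve $\gamma_-$ from the other. Choose a nonseparating curve $\kappa\subset F_0$ with
\begin{equation}\label{equation:Knot}
d_{\mathcal{C}}(\kappa,\gamma_+)\geq 3
\qquad\text{and}\qquad
d_{\mathcal{C}}(\kappa,\gamma_-)\geq 3 .
\end{equation}
This is possible because $\mathcal{C}(F_0)$ has infinite diameter and every curve is disjoint from a nonseparating one. Let $E^n$ be the exterior of the knot $\kappa$ in $M^n$. Since $\pi_1E^n$ maps onto $\pi_1M^n$, it is enough to prove the upper bounds of Theorem \ref{theorem:Main} for $E^n$ and the lower bounds for $M^n$.

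\begin{proposition}\label{proposition:Generators}
The group $G=\pi_1E^n$ has subgroups $G_0\leq G_1\leq\dots\leq G_{2n}$ and elements $t,a_1,b_1,\dots,a_{2n},b_{2n}$ such that
\begin{enumerate}
\item $G_0$ is generated by six elements,
\item for $1\leq j\leq 2n$ we have $G_j=\langle G_{j-1},a_j,b_j\rangle$, and both $u_{m_j}(a_j,b_j)$ and $w(a_j,b_j)$ lie in $G_{j-1}$,
\item $G=\langle G_{2n},t\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut $M^n$ along $F_0$ to obtain a chain $Z=Y_1\cup\dots\cup Y_{2n}$. Let $Z_0$ be the surface $F_-$ of $Y_1$, and let $Z_j=Y_1\cup\dots\cup Y_j\subset Z$. The manifold $E^n$ is homeomorphic to the result of regluing the two components of $\bd Z$ only along the complement of an annular neighborhood of $\kappa$. That complement is connected, so $G$ is generated by the image of $\pi_1Z$ and one further element $t$.

Choose a base point in $Z_0$, and let $G_j$ be the image of $\pi_1Z_j$ in $G$. Then (3) holds, and (1) holds because $Z_0$ has genus three. The surface $F_-$ of $Y_j$ lies in $Z_{j-1}$ and contains the base point of $Y_j$. Join the two base points by a path in $Z_{j-1}$, and let $a_j$ and $b_j$ be the resulting copies of $a$ and $b$. Now (2) follows from Lemma \ref{lemma:Block}(1).
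\end{proof}

\subsection{Bounding from above}

By Proposition \ref{proposition:Generators}, extending a homomorphism across one block amounts to solving two equations in two unknowns. We bound the number of solutions, whatever the right-hand sides may be.

\begin{lemma}\label{lemma:Solutions}
Let $N$ be a minimal normal subgroup of a finite group $Q$, and let $\alpha_0,\beta_0,q,q'\in Q$. Let $s$ be the number of pairs $(\alpha,\beta)\in N\alpha_0\times N\beta_0$ with
\[
u_m(\alpha,\beta)=q
\qquad\text{and}\qquad
w(\alpha,\beta)=q'.
\]
\begin{enumerate}
\item If $N$ is nonabelian, then $s\leq |N|^{3/2}$.
\item If $N$ is an abelian $p$-group and $p$ does not divide $m$, then $s\leq|N|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The second equation says that $\beta\alpha\beta^{-1}=\alpha^{-1}q'$. So if $(\alpha,\beta)$ and $(\alpha,\beta')$ are both solutions, then $\beta^{-1}\beta'$ lies in $C_N(\alpha)$, the centralizer of $\alpha$ in $N$. Counting commuting pairs in $N\alpha_0\times N$ in two ways, we get
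\[
s\leq\sum_{\alpha\in N\alpha_0}|C_N(\alpha)|
=\sum_{z\in N}|C_Q(z)\cap N\alpha_0|
\leq\sum_{z\in N}|C_N(z)| ,
\]
because $C_Q(z)\cap N\alpha_0$ is either empty or a coset of $C_N(z)$. The last sum is $|N|$ times the number of conjugacy classes of $N$. By Theorem \ref{theorem:Classes}, it is at most $|N|^{3/2}$.

(2) We may assume that there is a solution $(\alpha,\beta)$. Write $N$ additively, as a vector space over $\mathbb{F}_p$ on which $H=\langle\alpha,\beta\rangle$ acts by conjugation. Every pair in $N\alpha_0\times N\beta_0$ has the form $(x\alpha,y\beta)$ with $x,y\in N$. Expanding the two words shows that this pair is a solution if and only if
\begin{align}
(1+\alpha+\dots+\alpha^{m-1})\,x-\alpha^m\beta^{-2}(1+\beta)\,y&=0,\label{equation:First}\\
(1+\alpha\beta)\,x+\alpha(1-\beta\alpha\beta^{-1})\,y&=0.\label{equation:Second}
\end{align}

For any finite $\mathbb{F}_pH$-module $U$, let $K(U)\subset U\oplus U$ be the space of solutions of these linear equations. We will show that $|K(U)|\leq|U|$. If $U'$ is a submodule of $U$, then the sequence
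\[
0\to K(U')\to K(U)\to K(U/U')
\]
is exact. By induction on $|U|$, we may therefore assume that $U$ is simple.

If the map $K(U)\to U$ given by $(x,y)\mapsto x$ is injective, we are done. Otherwise there is a solution $(0,y)$ with $y\neq0$. Equation \eqref{equation:First} gives $\beta y=-y$. Equation \eqref{equation:Second} says that $\alpha$ fixes $\beta^{-1}y=-y$. So $y$ spans a submodule, which must be all of $U$. Hence $\alpha$ acts on $U$ as $1$ and $\beta$ acts as $-1$. On this module \eqref{equation:First} reads $mx=0$. Since $p$ does not divide $m$, every solution has $x=0$, and again $|K(U)|\leq|U|$.
\end{proof}

\begin{proposition}\label{proposition:Above}
For every $n$, we have $d(\pi_1E^n)\leq 4n+7$ and $\wh{d}(\pi_1E^n)\leq 3n+8$.
\end{proposition}

\begin{proof}
Proposition \ref{proposition:Generators} exhibits $4n+7$ generators of $G=\pi_1E^n$.

Let $N$ be a minimal normal subgroup of a finite group $Q$, and let $\bar\rho\colon G\to Q/N$ be a homomorphism. We count the lifts $\rho$ of $\bar\rho$. The value of $\rho$ on any element of $G$ is confined to one coset of $N$. So there are at most $|N|^6$ possibilities for $\rho|G_0$, and at most $|N|$ for $\rho(t)$.

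Once $\rho|G_{j-1}$ is fixed, the restriction $\rho|G_j$ is determined by the pair $(\rho(a_j),\rho(b_j))$. The values of $u_{m_j}$ and $w$ on this pair are already prescribed, by Proposition \ref{proposition:Generators}(2), so Lemma \ref{lemma:Solutions} applies. Consider two consecutive blocks, one with $m_j=2$ and one with $m_j=3$. If $N$ is nonabelian, each block allows at most $|N|^{3/2}$ pairs. If $N$ is an abelian $p$-group, then $p$ fails to divide at least one of $2$ and $3$. The corresponding block allows at most $|N|$ pairs, and the other trivially allows at most $|N|^2$. In all cases the two blocks together allow at most $|N|^3$ possibilities.

Thus $\bar\rho$ has at most $|N|^{3n+7}$ lifts. By Theorem \ref{theorem:LiftsBoundRank}, $\wh{d}(G)\leq 3n+8$.
\end{proof}

\subsection{Bounding from below}

\begin{proposition}\label{proposition:Below}
For every $n$, we have $d(\pi_1M^n)\geq 4n+1$ and $\wh{d}(\pi_1M^n)\geq 3n+1$.
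\end{proposition}

\begin{proof}
The group $\pi_1M^n$ is the fundamental group of a graph of groups over a cycle of length $2n$, with vertex groups $\pi_1Y_j$ and edge groups $\pi_1F_j$. By Lemma \ref{lemma:Block}(2), each vertex group has a surjection onto $D_{m_j}$ which is trivial on both adjacent edge groups. These maps combine to give a surjection
\[
\pi_1M^n\longrightarrow D_{m_1}*D_{m_2}*\dots*D_{m_{2n}}*\Z .
\]
The groups $D_2\cong(\Z/2)^2$ and $D_3\cong S_3$ both have rank two. By Grushko's theorem, the free product has rank $4n+1$. Since $D_3$ maps onto $\Z/2$, the free product also maps onto the finite group $(\Z/2)^{3n+1}$, which has rank $3n+1$.
\end{proof}

\subsection{Hyperbolicity}

The inequalities of Theorem \ref{theorem:Main} are now established. They did not use conditions \eqref{equation:Distance} and \eqref{equation:Knot}, whose purpose is to exclude essential tori.

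\begin{proposition}\label{proposition:Hyperbolic}
For every $n$, the manifolds $M^n$ and $M^n\rmv\kappa$ are hyperbolic of finite volume.
\end{proposition}

\begin{proof}
Let $F$ be the union of the surfaces $F_j$. By Lemma \ref{lemma:Block}(3), $M^n$ is irreducible and $F$ is incompressible. The knot $\kappa$ is therefore not null-homotopic, so $E^n$ is irreducible too. Both manifolds are Haken.

Let $S$ be an incompressible torus in $M^n$ or in $M^n\rmv\kappa$. Isotope it, within that manifold, to meet $F$ minimally. By Lemma \ref{lemma:Block}(3), the intersection is not empty. The usual innermost disk argument shows that each curve of $S\cap F$ is essential in both $S$ and $F$. So $F$ cuts $S$ into annuli, each of which is either essential or boundary parallel in its block. By Lemma \ref{lemma:Block}(4) and \eqref{equation:Distance}, the annulus sets on the two sides of any $F_j$ are disjoint. Hence the two annuli adjacent to a curve of $S\cap F$ cannot both be essential.

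First, suppose that the ambient manifold is $M^n$. A boundary parallel annulus would allow us to reduce $|S\cap F|$, so all of the annuli are essential. This is a contradiction, and $M^n$ contains no incompressible torus.

Second, suppose that the ambient manifold is $M^n\rmv\kappa$. By minimality, each boundary parallel annulus is parallel to an annulus in $F_0$ which contains $\kappa$. Say that such an annulus \emph{straddles} $\kappa$. Its boundary curves are parallel to $\kappa$, so by \eqref{equation:Knot} and Lemma \ref{lemma:Block}(4) they lie in neither annulus set. The annuli adjacent to it in $S$ must then straddle $\kappa$ as well. Since at least one annulus is boundary parallel, all of them straddle $\kappa$. The straddling annuli on either side of $F_0$ are disjoint, and therefore nested. The innermost annulus on each side joins the two curves of $S\cap F_0$ which are nearest to $\kappa$ on its left and right. These two annuli form a torus, which must be $S$, and which bounds a regular neighborhood of $\kappa$. So every incompressible torus in $E^n$ is boundary parallel.

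By the torus theorem \cite{JacSha} and Thurston's hyperbolization theorem for Haken manifolds \cite{Thu}, each of $M^n$ and $E^n$ either is Seifert fibered or has hyperbolic interior of finite volume. A Seifert fibered space in which every incompressible torus is boundary parallel has fundamental group of rank at most three. By Proposition \ref{proposition:Below}, both of our groups have rank at least five. So both manifolds are hyperbolic.
\end{proof}

Propositions \ref{proposition:Above}, \ref{proposition:Below} and \ref{proposition:Hyperbolic} together prove Theorem \ref{theorem:Main}.

\end{document}
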